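# Minimal orbifold curves, weighted projective spaces, and conical Ricci-flat metrics on $\mathbb C^m$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the orbifold Mori–Mukai conjecture of C. Li and Z. Zhou: an $n$-dimensional Fano orbifold whose teardrop curves all have length at least $n+1$ is a finite quotient of a weighted projective space. We deduce Shokurov's smoothness conjecture for a class of singularities containing all isolated Fano cones. Combined with a theorem of Li and Zhou, this shows in every dimension that an asymptotically conical Ricci-flat Kähler metric on $\mathbb C^m$ with smooth link is flat. It also shows that every Kähler orbifold compactification of $\mathbb C^m$ by a smooth divisor is a weighted projective space.

## 1. Introduction

We work over $\mathbb C$. D. Li and X. Yang [LY] proved that a projective manifold with strictly nef tangent bundle is $\mathbb P^n$. Their idea is to use positivity only one curve at a time. On a rational curve, the splitting of the tangent bundle and the differential of the curve force anticanonical degree at least $n+1$. By Cho–Miyaoka–Shepherd-Barron [CMS], this inequality determines the variety.

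For orbifolds, the same inequality is also forced by a large minimal log discrepancy. Proving the orbifold version of [CMS] is our main task.

An *orbifold* is a connected smooth separated Deligne–Mumford stack of finite type with trivial generic stabilizer. A *teardrop curve* in an $n$-dimensional orbifold $\mathcal Y$ is a nonconstant representable morphism $f:\mathbb P(1,\ell)\to\mathcal Y$, where $\ell\ge1$. Write $f^*T_{\mathcal Y}=\bigoplus_{i=1}^n\mathcal O(b_i)$. The *length* of $f$ is the integer

$$d(f)=\sum_i\lceil b_i/\ell\rceil=-K_{\mathcal Y}\cdot f+\operatorname{age}(g^{-1}),$$

where $g$ is the monodromy at the orbifold point.

Following the criterion in [LY], call a vector bundle on $\mathcal Y$ *strictly nef* if, after pullback by any nonconstant map from a smooth projective curve, every quotient line bundle has positive degree.

**Theorem A.** *For a projective orbifold $\mathcal Y$ of dimension $n\ge1$, the following are equivalent.*

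1. *There is a finite étale Galois cover $\mathbb P(w_0,\dots,w_n)\to\mathcal Y$ by a weighted projective stack.*
2. *$T_{\mathcal Y}$ is strictly nef.*
3. *$-K_{\mathcal Y}$ is ample, and $d(f)\ge n+1$ for every teardrop curve $f$.*
4. *For some ample line bundle $H$, there is a teardrop curve $f_0$ with $d(f_0)\ge n+1$ whose $H$-degree is minimal among all teardrop curves.*

The implication (3)⇒(1) is Conjecture 2.9 of C. Li and Z. Zhou [LZ2], recorded as open in November 2026 in [GS]. The best previous results were these:

- the case of manifolds [CMS, Ke], extending Mori's theorem [Mo];
- a characterization of ordinary $\mathbb P^n$ among varieties with quotient singularities [Ch];
- conclusion (1) under the assumption that $T_{\mathcal Y}$ is ample [LZ2, Theorem 1.3].

### Minimal log discrepancies

Let $(X,o)$ be a normal $\mathbb Q$-Gorenstein singularity of dimension $m$. Shokurov [Sh] conjectured that $\operatorname{mld}_o(X)\le m$, and that $\operatorname{mld}_o(X)>m-1$ forces $o$ to be smooth.

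The upper bound was proved for isolated Fano cones in [LZ2], and in general in the recent preprint [LSC]. The smoothness statement is known in dimension at most three, for toric singularities [Am], and for local complete intersections [EM]. To my knowledge it was open for isolated Fano cones in every dimension $m\ge4$.

A *quasi-smooth blow-up* of $(X,o)$ is a projective birational morphism $\mu:X'\to X$, an isomorphism over $X\setminus\{o\}$, such that:

- $E=\mu^{-1}(o)_{\rm red}$ is a prime divisor and $-E$ is $\mu$-ample;
- near each point of $E$, the pair $(X',E)$ is analytically a finite linear quotient of $(\mathbb C^m,\text{hyperplane})$.

Suppose $X$ has a good $\mathbb G_m$-action with vertex $o$, and $X\setminus\{o\}$ is smooth or has quotient singularities. Then the weighted blow-up defined by the grading is quasi-smooth. In particular, every isolated Fano cone has a quasi-smooth blow-up.

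**Theorem B.** *Let $(X,o)$ be a normal $\mathbb Q$-Gorenstein singularity of dimension $m\ge2$ that has a quasi-smooth blow-up. If $\operatorname{mld}_o(X)>m-1$, then $X$ is smooth at $o$.*

We do not prove the smoothness conjecture for arbitrary singularities. Theorem B does, however, cover the case needed for the next two results.

### Applications to $\mathbb C^m$

**Theorem C.** *Every complete asymptotically conical Ricci-flat Kähler metric on $\mathbb C^m$, $m\ge 2$, whose asymptotic cone has smooth link is flat.*

This is [LZ1, Conjecture 1.2], which goes back to questions of Calabi and Tian. It was known for $m=2$ by Tian [Ti] and for $m=3$ by Li–Zhou [LZ1]. Li and Zhou reduced the general case to Shokurov's conjecture.

**Theorem D.** *Let $\mathcal X$ be a compact Kähler orbifold and $\mathcal D\subset\mathcal X$ a connected smooth orbifold divisor with $\mathcal X\setminus\mathcal D$ biholomorphic to $\mathbb C^m$, $m\ge2$. Then*

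$$(\mathcal X,\mathcal D)\cong\big(\mathbb P(1,w_1,\dots,w_m),\ \mathbb P(w_1,\dots,w_m)\big).$$

This proves Conjecture D of Gathercole–Simeonov [GS], without their assumption that the orbifold points are isolated. It was known for manifolds [LZ1] and for a single orbifold point [GS].

### Method

Kebekus's proof [Ke] of the theorem of [CMS] uses curves through a general point, all of which are free. A minimal teardrop curve may be forced to pass through a special point, so this is not available to us.

Instead we write the minimal curves as tuples of polynomials. Translating the variable gives a multivalued vector field on the affine cone over $\mathcal Y$. A degree estimate on one curve at a time shows that its distinct branches cannot collide along a divisor. It therefore becomes single-valued on a finite étale cover. There its flow moves the vertex, so the vertex is a quotient singularity.

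The degree estimate descends from Miyaoka's birationality argument in [CMS, Ke]. The use of vector fields of negative weight goes back to Mori–Sumihiro [MS] and Wahl [Wa]. The use of teardrop curves, and their relation to discrepancies, comes from [LZ2].

## 2. Preliminaries

Let $Y$ be the coarse space of an orbifold $\mathcal Y$. Its branch divisor is $\Delta=\sum(1-1/q_D)D$, where $q_D$ is the order of the generic stabilizer along $D$. The pair $(Y,\Delta)$ determines $\mathcal Y$, also locally in the analytic topology (see [GeS]). A vector field on $\mathcal Y$ is tangent to each component of $\Delta$, because in a chart it is invariant under the corresponding reflection.

Put $\mathbb T_\ell=\mathbb P(1,\ell)=\mathbb A^1_z\cup\{\infty\}$, where the marked point $\infty$ has stabilizer $\mu_\ell$. Its Picard group is generated by $\mathcal O(1)=\mathcal O(\infty)$, of degree $1/\ell$. We have

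$$T_{\mathbb T_\ell}=\mathcal O(\ell+1),\qquad \chi(\mathcal O(b))=\lfloor b/\ell\rfloor+1,\qquad h^0(\mathcal O(b))=\max\{0,\chi(\mathcal O(b))\}.$$

Every vector bundle on $\mathbb T_\ell$ is a sum of line bundles [MT]. Hence

$$d(f)=\chi\big(f^*T_{\mathcal Y}(-1)\big).$$

We use three known facts about a projective orbifold $\mathcal Y$.

**(F1)** The stack $\mathcal K_{0,1}(\mathcal Y,h)$ of one-pointed genus zero twisted stable maps of degree $h$ is proper. It is quasi-finite over the corresponding stack of stable maps to $Y$ [AV, Theorem 1.4.1]. A twisted stable map is representable, and its source is stacky only at nodes and markings.

**(F2)** Deformations of a teardrop curve $f$ that are fixed on the gerbe $\infty$ have tangent space $H^0(f^*T_{\mathcal Y}(-1))$ and obstructions in $H^1(f^*T_{\mathcal Y}(-1))$. So their parameter space has dimension at least $d(f)$ at $f$ ([Ol]; [LZ2, Lemma 2.2]).

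**(F3)** If $-K_{\mathcal Y}$ is ample, then $\mathcal Y$ contains a teardrop curve ([LZ2, Proposition 2.6]; compare [CT]).

## 3. Proof of (4)⇒(1)

Replacing $H$ by a multiple, assume it is the hyperplane bundle of an embedding $Y\subset\mathbb P^N$. Let $h$ be the degree of $f_0$. Choose coordinates so that $f_0(\infty)$ lies over $x=[1:0:\dots:0]$.

Let $\widehat Y\subset\mathbb C^{N+1}$ be the affine cone over $Y$, and set

$$\mathcal P=\mathcal Y\times_Y(\widehat Y\setminus0).$$

This is a $\mathbb G_m$-bundle over $\mathcal Y$, with coarse space $\widehat Y\setminus0$. Its tangent bundle descends to the Atiyah bundle $\mathcal A$ on $\mathcal Y$:

$$0\to\mathcal O_{\mathcal Y}\to\mathcal A\to T_{\mathcal Y}\to0.\tag{3.1}$$

### 3.1. The cone of minimal curves

Let $A$ be the affine space of tuples $P=(P_0,\dots,P_N)$ of polynomials in $z$, with $P_0$ monic of degree $h$ and $\deg P_i<h$ for $i>0$. A degree $h$ map $\mathbb P^1\to\mathbb P^N$ sending $\infty$ to $x$ is given by a unique $P\in A$, and the entries of this $P$ have no common zero.

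Let $A_0\subset A$ be the subspace where the coefficient of $z^{h-1}$ in $P_0$ vanishes. Then

$$A_0\times\mathbb A^1\cong A,\qquad (Q,c)\mapsto Q(z+c).$$

Let $\mathbb G_m$ act by $(\lambda P)(z)=\lambda^hP(z/\lambda)$. The coordinate $c$ has weight $1$. The action on $A_0$ has positive weights, with origin $O=(z^h,0,\dots,0)$.

Let $W\subset A_0$ consist of $O$ and the tuples that give the coarse map of some degree $h$ teardrop curve sending $\infty$ to $x$. This set is $\mathbb G_m$-stable.

**Lemma 3.1.** *The set $W$ is closed, and the map $W\times\mathbb A^1\to\widehat Y$, $(Q,c)\mapsto Q(c)$, is finite.*

*Proof.* Suppose some point of $\mathcal K_{0,1}(\mathcal Y,h)$ has reducible source. Its dual tree has at least two leaves. Each leaf has at most two special points, so by stability no leaf is contracted. Some leaf does not contain the marking. That leaf is a teardrop curve of degree less than $h$, contradicting minimality. So all sources are irreducible.

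The locus in $\mathcal K_{0,1}(\mathcal Y,h)$ where the marking maps to $x$ is proper by (F1). Taking the coarse map and centering the coordinate defines a morphism from this locus to the weighted projective variety $(A_0\setminus O)/\mathbb G_m$. Its image is $(W\setminus O)/\mathbb G_m$, so $W$ is closed.

The map $(Q,c)\mapsto Q(c)$ is homogeneous of weight $h$. If $Q\in W\setminus O$, then $Q(c)\ne0$ for all $c$. Also $O(c)=(c^h,0,\dots,0)$. Thus the preimage of the vertex is the vertex. A graded morphism of positively graded affine cones with this property is finite. ∎

**Lemma 3.2.** *There is an $n$-dimensional irreducible component $W_1$ of $W$ with the following property. A general point of $W_1$ comes from a teardrop curve $f:\mathbb T_\ell\to\mathcal Y$ for which $f^*\mathcal A(-\ell)$ is a sum of line bundles of degree at most $0$.*

*Proof.* By (F2), $f_0$ belongs to a family $(f_s)_{s\in S}$, fixed on $\infty$, with $S$ an irreducible variety and $\dim S\ge d(f_0)$. We may assume each isomorphism class occurs only finitely often. By (F1), the map $S\to W\times\mathbb A^1$ recording the coarse map is quasi-finite. Lemma 3.1 gives

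$$n+1\le d(f_0)\le\dim S\le\dim(W\times\mathbb A^1)\le n+1.$$

So $d(f_s)=n+1$ for all $s$, and $S$ dominates $W_1\times\mathbb A^1$ for an $n$-dimensional component $W_1$ of $W$. Moreover, $W_1\times\mathbb A^1\to\widehat Y$ is surjective.

It follows that $s\mapsto f_s(0)$ is dominant. Take $f=f_s$ with $s$ general. By generic smoothness, the sections of $f^*T_{\mathcal Y}(-1)=\bigoplus\mathcal O(b_i-1)$ generate its fibre at $0$. Hence all $b_i\ge1$, and

$$\dim\operatorname{Hom}(T_{\mathbb T_\ell},f^*T_{\mathcal Y})=\sum_i\big(\lceil b_i/\ell\rceil-1\big)=d(f)-n=1.$$

This space is therefore spanned by $df$.

By (3.1), $\operatorname{Hom}(T_{\mathbb T_\ell},f^*\mathcal A)$ injects into $\mathbb C\cdot df$. A lift of $df$ to $f^*\mathcal A$ would be a holomorphic connection on $f^*H$. No such connection exists, since $f^*H$ has positive degree. Thus $H^0(f^*\mathcal A(-\ell-1))=0$, which is the assertion. ∎

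Let $M=\operatorname{Spec}R$ be the normalization of $W_1$. It is a positively graded cone, and we call its vertex $0$. Put $V=M\times\mathbb A^1=\operatorname{Spec}R[c]$. We have a finite surjective morphism

$$e:V\to\widehat Y,\qquad e(\lambda v)=\lambda^he(v).$$

For $r\in M\setminus0$, the restriction of $e$ to the line $\{r\}\times\mathbb A^1$ comes from a teardrop curve, so it lifts to $\mathcal P$.

A prime divisor of $V$ is *horizontal* if it dominates $M$. Otherwise it has the form $G_0\times\mathbb A^1$, and we call it *vertical*.

### 3.2. A multivalued vector field

Let $\partial=\partial/\partial c$ and $\delta=\deg e$. Let $U\subset\widehat Y\setminus0$ be the dense open set over which $e$ is étale and $\mathcal P$ has trivial stabilizers. For $y\in U$ and $v\in e^{-1}(y)$, put

$$\xi(v)=de_v(\partial)\in T_y\mathcal P.$$

Define sections $\sigma_k$ of $\operatorname{Sym}^kT_{\mathcal P}$ over $U$ by

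$$\Phi_y(t)=\prod_{v\in e^{-1}(y)}\big(t-\xi(v)\big)=\sum_{k=0}^{\delta}(-1)^k\sigma_k(y)\,t^{\delta-k}.\tag{3.2}$$

**Lemma 3.3.** *Each $\sigma_k$ extends regularly to $\mathcal P$. It vanishes unless $h$ divides $k$, and in that case it descends to a section*

$$\sigma_k\in H^0\big(\mathcal Y,\operatorname{Sym}^k\mathcal A\otimes H^{-k/h}\big).$$

*Proof.* It suffices to extend $\sigma_k$ across the general point of each prime divisor $D\subset\widehat Y\setminus0$. Choose rational functions $y_0,\dots,y_n$ that are coordinates there, with $D=\{y_0=0\}$. Let $q=q_D$. An orbifold chart has coordinates $u=y_0^{1/q},y_1,\dots,y_n$. In this chart $\xi$ has components $\partial u,\partial y_1,\dots,\partial y_n$.

Let $G\subset V$ be a prime divisor over $D$, and put $a=\operatorname{ord}_G(y_0)$. The functions $\partial y_i$ are regular along $G$. We claim that the same holds for

$$(\partial u)^q=q^{-q}\,(\partial y_0)^q/y_0^{q-1}.$$

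If $G$ is vertical, it has a uniformizer killed by $\partial$. Then $\operatorname{ord}_G(\partial y_0)\ge a$, and the claim follows.

If $G$ is horizontal, a general line $\{r\}\times\mathbb A^1$ meets $G$ transversally at a general point. On this line $y_0$ vanishes to order $a$. The line lifts locally to the chart, where $y_0=u^q$, so $q$ divides $a$. Therefore

$$\operatorname{ord}_G\big((\partial u)^q\big)\ge q(a-1)-(q-1)a=a-q\ge0.$$

Thus all branches of $\xi$ are bounded in the chart near a general point of $D$, and $\sigma_k$ extends.

Since $c$ has weight $1$, we have $(\lambda^h)_*\xi(v)=\lambda\,\xi(\lambda v)$. Hence $(\lambda^h)_*\sigma_k=\lambda^k\sigma_k$. Taking $\lambda^h=1$ shows that $\sigma_k=0$ unless $h\mid k$. If $h\mid k$, the product of $\sigma_k$ with any local homogeneous function of degree $k/h$ is invariant. This gives the last assertion. ∎

### 3.3. The branches separate on an étale cover

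The polynomial $\Phi_y$ is now defined at every point $y$ of $\mathcal P$. For a vector space $T$, the map $T^\delta\to\bigoplus_{k=1}^\delta\operatorname{Sym}^kT$ given by the elementary symmetric functions is finite. So $\Phi_y$ is always a product of factors $t-\xi_j$ with $\xi_j\in T_y\mathcal P$, and these roots vary continuously with $y$.

Let $\nu(y)$ be the number of distinct roots. This function is lower semicontinuous in the Zariski topology, and it depends only on the image of $y$ in $Y$. Let $Z\subsetneq Y$ be the closed set where $\nu$ is smaller than its generic value.

**Lemma 3.4.** *The set $Z$ contains no divisor.*

*Proof.* Let $f$ be a general curve as in Lemma 3.2. Since $f^*H\cong\mathcal O(\ell h)$, Lemma 3.3 gives

$$f^*\sigma_k\in H^0\big(\mathbb T_\ell,\operatorname{Sym}^k(f^*\mathcal A(-\ell))\big).$$

Write $f^*\mathcal A(-\ell)=\mathcal O^{\oplus a}\oplus\mathcal N$, where $\mathcal N$ is a sum of negative line bundles. Every global section of the $k$-th symmetric power is a constant element of $\operatorname{Sym}^k\mathbb C^a$. So $f^*\Phi$ has constant coefficients, and $\nu$ is constant along the whole curve, including $\infty$.

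A general curve is not contained in $Z$, because $e$ is surjective. Hence a general curve is disjoint from $Z$. In particular, $x\notin Z$.

Suppose $Z$ contains a prime divisor $Z_1$. Choose a prime divisor $G\subset V$ mapping onto the cone over $Z_1$. It is $\mathbb G_m$-stable, being a component of a stable closed set.

If $G$ is horizontal, then a general curve meets $Z_1$, a contradiction. If $G=G_0\times\mathbb A^1$ is vertical, then $G_0$ contains the vertex of $M$. So $e(G)$ contains $e(0,1)=(1,0,\dots,0)$. This gives $x\in Z_1$, again a contradiction. ∎

Let $\Gamma$ be the closure of $\xi(e^{-1}(U))$ in the total space of $T_{\mathcal P}$, with its reduced structure. It is irreducible and finite over $\mathcal P$. Its fibre over $y$ is the set of roots of $\Phi_y$.

Away from the preimage of $Z$, the distinct roots are locally continuous single-valued functions. They are holomorphic on a dense Zariski open set, and hence holomorphic. So $\Gamma\to\mathcal P$ is étale there. By Lemma 3.4 and purity of the branch locus, the normalization $\mathcal P_1$ of $\Gamma$ is a connected finite étale cover of $\mathcal P$.

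The map $\mathcal P_1\to T_{\mathcal P}$ is a section of the pullback of $T_{\mathcal P}$. Since the cover is étale, this section is a regular vector field $\xi_1$ on $\mathcal P_1$.

### 3.4. Moving the vertex

Let $K_1$ be the function field of $\mathcal P_1$. The map $\xi$ gives inclusions

$$\mathbb C(\widehat Y)\subset K_1\subset\mathbb C(V).$$

The field $K_1$ is generated by the linear coordinates of $\widehat Y$ and their $\partial$-derivatives. These are homogeneous, so $K_1$ is $\mathbb G_m$-stable.

By construction, the derivations $\xi_1$ and $\partial$ agree on $\mathbb C(\widehat Y)$. They therefore agree on its finite extension $K_1$. In particular, $\partial K_1\subset K_1$.

The integral closure of $\mathbb C[\widehat Y]$ in $K_1$ is $K_1\cap R[c]$. This is a graded subring of $R[c]$, stable under $\partial$. Let $\widehat Y_1$ be its spectrum and $o_1$ its vertex. Then $\widehat Y_1\setminus o_1$ is the coarse space of $\mathcal P_1$. Let $\Delta_1$ be the closure of its branch divisor.

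The derivation $\partial$ is locally nilpotent, so it defines a $\mathbb G_a$-action on $\widehat Y_1$. This action has two properties.

- It preserves each component of $\Delta_1$, because $\xi_1$ is a vector field on the orbifold $\mathcal P_1$.
- It moves $o_1$. Indeed, $V\to\widehat Y_1$ is finite and equivariant, so the orbit of $o_1$ is the image of $\{0\}\times\mathbb A^1$, which is a curve.

Consequently the germ of $(\widehat Y_1,\Delta_1)$ at $o_1$ is isomorphic to its germ at some other point. So, over a punctured neighbourhood of $o_1$, the orbifold $\mathcal P_1$ is isomorphic to

$$[(\mathbb B\setminus0)/\Pi],$$

where $\mathbb B\subset\mathbb C^{n+1}$ is a ball and $\Pi$ is a finite unitary group.

By scaling, each open set $\{|y|<\varepsilon\}\subset\mathcal P_1$ has the same fundamental group as $\mathcal P_1$. Here $y$ denotes the image in $\mathbb C^{N+1}$. These sets and the quotients of smaller punctured balls form mutually cofinal systems. Since $n+1\ge2$, it follows that inclusion induces an isomorphism $\Pi\cong\pi_1(\mathcal P_1)$.

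Thus the universal cover $\mathcal P_2\to\mathcal P_1$ is finite, and over our punctured neighbourhood it is $\mathbb B\setminus0$. Extend it to a finite cover $\widehat Y_2\to\widehat Y_1$ of normal affine varieties. By normality, the germ of $\widehat Y_2$ over $o_1$ is $(\mathbb B,0)$.

After passing to a finite cover of $\mathbb G_m$, the action lifts to $\widehat Y_2$. A positively graded cone with smooth vertex is an affine space, so $\widehat Y_2\cong\mathbb C^{n+1}$, with positive weights $w_0,\dots,w_n$. The stabilizers of $\mathcal P_2$ are trivial near the vertex, and hence everywhere by scaling. So $\mathcal P_2=\mathbb C^{n+1}\setminus0$.

Divide the weights by their greatest common divisor. The smooth morphism $\mathbb C^{n+1}\setminus0\to\mathcal Y$ is $\mathbb G_m$-invariant over the non-stacky locus of $\mathcal Y$. The isomorphism expressing this invariance extends uniquely, because $\mathcal Y$ has finite diagonal and the source is normal. We obtain a proper étale morphism

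$$\mathbb P(w_0,\dots,w_n)\to\mathcal Y.$$

It is representable, because the stabilizers of the source act faithfully on tangent spaces. It is Galois, because the source is simply connected. This proves (4)⇒(1). ∎

## 4. The remaining implications in Theorem A

**(3)⇒(4).** This follows from (F3).

**(1)⇒(2).** By the Euler sequence, $T_{\mathbb P(w)}$ is a quotient of $\bigoplus\mathcal O(w_i)$, so it is strictly nef. Every curve in $\mathcal Y$ lifts to $\mathbb P(w)$ after a finite cover.

**(2)⇒(3).** We adapt the argument of [LY]. Let $f$ be a teardrop curve. Pulling back along a finite cover $\mathbb P^1\to\mathbb T_\ell$ shows that all $b_i\ge1$. Since $df\ne0$, some $b_i\ge\ell+1$. Thus $d(f)\ge n+1$.

It remains to show that the nef class $-K_{\mathcal Y}$ is ample.

Suppose first that $K_{\mathcal Y}\equiv0$. Yau's theorem for orbifolds gives a Ricci-flat Kähler metric (see [Ca]). On a smooth projective variety that maps generically finitely onto $\mathcal Y$, the pullback of $T_{\mathcal Y}$ is numerically flat. Its real Chern classes therefore vanish [DPS, Theorem 1.18]. Hence $c_2(\mathcal Y)=0$, and the metric is flat. By Bieberbach's theorem, $\mathcal Y$ has a finite étale cover by a torus, which is projective. Any curve in this torus contradicts strict nefness.

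So $K_{\mathcal Y}$ is not nef, and the klt pair $(Y,\Delta)$ has an extremal contraction $\varphi:Y\to B$.

We claim that every effective Cartier divisor $D$ on $Y$ is nef. Given a curve $\gamma:C\to\mathcal Y$, let $k$ be the multiplicity of $D$, measured in a chart, at a general point of its image. The leading term of an equation of $D$ defines a nonzero map

$$\operatorname{Sym}^k\gamma^*T_{\mathcal Y}\to\gamma^*\mathcal O(D).$$

The source is nef, so $\deg\gamma^*D\ge0$. This proves the claim.

It follows that every big divisor on $Y$ is ample, so $\varphi$ is not birational. If $\dim B>0$, then $T_{\mathcal Y}$ has a trivial quotient on a curve in a general fibre, which is impossible. So $B$ is a point and $-K_{\mathcal Y}$ is ample. ∎

## 5. Proof of Theorem B

Write $m=n+1$, and shrink $X$ around $o$. Let $\mathcal X'$ be the canonical smooth stack of $X'$, whose stabilizers contain no reflections. The divisor $E$ defines a smooth divisor $\mathcal E\subset\mathcal X'$. This is a projective orbifold of dimension $n$, and $L=\mathcal O(-\mathcal E)|_{\mathcal E}$ is ample.

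Let $r=A_X(E)$ be the log discrepancy of $E$. Then $r\ge\operatorname{mld}_o(X)>0$, and

$$K_{\mathcal X'}+(1-r)\mathcal E=\mu^*K_X,\qquad -K_{\mathcal E}\equiv rL.\tag{5.1}$$

In particular, $\mathcal E$ is Fano. The next lemma is a form of the Reid–Tai formula. For isolated cones it is [LZ2, Proposition 2.1].

**Lemma 5.1.** *We have*

$$\operatorname{mld}_o(X)=\inf\,(rv_0+v_1+\dots+v_n).$$

*The infimum is over points $y\in\mathcal E$, elements $g\in\operatorname{Aut}(y)$, and vectors $v\in\mathbb Q_{>0}\times\mathbb Q_{\ge0}^n$ such that $g$ acts on $L_y^{-1}$ by $e^{2\pi iv_0}$ and on $T_y\mathcal E$ with eigenvalues $e^{2\pi iv_1},\dots,e^{2\pi iv_n}$. In particular, $\operatorname{mld}_o(X)$ depends only on $(\mathcal E,L)$.*

*Proof.* Given $(y,g,v)$, choose coordinates $u_0,\dots,u_n$ in a chart at $y$ that diagonalize $g$, with $\mathcal E=\{u_0=0\}$. The monomial valuation with weights $v$ takes integer values on $g$-invariant functions. So it restricts on $X$ to $k\operatorname{ord}_F$, where $k$ is a positive integer and $F$ is a divisor with centre $o$. By (5.1),

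$$kA_X(F)=rv_0+v_1+\dots+v_n.$$

This proves the inequality $\le$.

Conversely, let $F$ be a divisor with centre $o$. Take a chart at a point $y$ of its centre on $X'$. Take a divisor $\widetilde F$ over this chart that lies over $F$ and whose centre contains $y$. Its inertia group is cyclic, say of order $a$. Let $g$ be the generator that acts on a uniformizer by $e^{2\pi i/a}$, modulo higher order terms.

Choose coordinates for $g$ as above, and put $v_j=\operatorname{ord}_{\widetilde F}(u_j)/a$. Then $(y,g,v)$ satisfies the stated conditions. The union of the coordinate hyperplanes is log canonical, so the ramification formula and (5.1) give

$$aA_X(F)\ge\sum_{j=0}^n\operatorname{ord}_{\widetilde F}(u_j)+(r-1)\operatorname{ord}_{\widetilde F}(u_0).$$

Dividing by $a$ proves the inequality $\ge$. ∎

**Step 1: $\mathcal E$ is a quotient of a weighted projective space.** Let $f$ be a teardrop curve in $\mathcal E$. Write $f^*L=\mathcal O(k)$, with $k>0$, and $f^*T_{\mathcal E}=\bigoplus\mathcal O(b_j)$. Let $g$ be the image of the generator of $\mu_\ell$ that acts on the fibre of $\mathcal O(1)$ by $e^{-2\pi i/\ell}$. Apply Lemma 5.1 with

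$$v_0=k/\ell,\qquad v_j=\lceil b_j/\ell\rceil-b_j/\ell.$$

Since $rk=\sum b_j$ by (5.1), we obtain Li and Zhou's inequality $d(f)\ge\operatorname{mld}_o(X)$. As $d(f)$ is an integer and $\operatorname{mld}_o(X)>n$, we get $d(f)\ge n+1$. Theorem A gives a finite étale cover $\mathbb P(w)\to\mathcal E$.

**Step 2: the cover is trivial.** The pullback of $L$ to $\mathbb P(w)$ is a positive power of $\mathcal O(1)$. So the complement of the zero section in $L^{-1}$ has a finite étale cover by $\mathbb C^m\setminus0$. This is its universal cover. Let $\Pi$ be the deck group. Its action extends to $\mathbb C^m$, fixing $0$, and

$$X_0:=\operatorname{Spec}\bigoplus_{j\ge0}H^0(\mathcal E,L^j)=\mathbb C^m/\Pi.$$

Along $\mathcal E$, the total space of $L^{-1}$ has the same linear stabilizer representations as $\mathcal X'$. So it has no stabilizers in codimension one, and no nontrivial element of $\Pi$ fixes a divisor pointwise. Its coarse space is a quasi-smooth blow-up of $X_0$ with the same pair $(\mathcal E,L)$. Lemma 5.1 gives

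$$\operatorname{mld}_0(X_0)=\operatorname{mld}_o(X)>m-1.$$

Suppose $1\ne g\in\Pi$. Write its eigenvalues on $T_0\mathbb C^m$ as $e^{2\pi i\theta_j}$, with $0<\theta_j\le1$. The corresponding monomial valuation shows that $\operatorname{mld}_0(X_0)\le\sum\theta_j$. Adding the same inequality for $g^{-1}$ gives

$$2\operatorname{mld}_0(X_0)\le m+\dim_0\operatorname{Fix}(g)\le2m-2,$$

a contradiction. So $\Pi=1$ and $(\mathcal E,L)=(\mathbb P(w),\mathcal O(1))$.

**Step 3: $X$ is smooth.** Put $\mathfrak a_j=(\mu_*\mathcal O(-j\mathcal E))_o$. We have $H^1(\mathcal E,L^j)=0$ for all $j\ge0$. By the theorem on formal functions, $R^1\mu_*\mathcal O(-j\mathcal E)=0$ for all $j\ge0$. Hence

$$\bigoplus_{j\ge0}\mathfrak a_j/\mathfrak a_{j+1}=\bigoplus_{j\ge0}H^0(\mathcal E,L^j),$$

which is a polynomial ring in $m$ variables. Now $\mathfrak a_1=\mathfrak m_o$, and $\mathfrak a_j\subset\mathfrak m_o^2$ for large $j$. So lifts of these $m$ variables span $\mathfrak m_o/\mathfrak m_o^2$, and $X$ is smooth at $o$. ∎

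**Corollary 5.2.** *Let $(X,o)$ be a normal isolated singularity of dimension $m\ge2$ with a quasi-smooth blow-up, for example one with a good $\mathbb G_m$-action. If its link is contactomorphic to the standard sphere, then $X$ is smooth at $o$.*

*Proof.* By McLean [Mc, Theorem 1.1 and the discussion following it], a normal isolated singularity with standard contact link is $\mathbb Q$-Gorenstein and has $\operatorname{mld}_o(X)=m$. Apply Theorem B. ∎

## 6. Proofs of Theorems C and D

Let $(\mathcal C,g_0,J_0)$ be a Kähler cone with smooth link and radius function $\rho$. With its vertex added, it is a normal affine variety with a good $\mathbb G_m$-action.

A complete Kähler manifold with metric $g$ and complex structure $J$ is *asymptotically conical* with cone $\mathcal C$ if the following holds. There is a diffeomorphism $\Psi$ from $\{\rho>1\}$ onto the complement of a compact set, and an $\varepsilon>0$, such that

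$$|\nabla_{g_0}^j(\Psi^*g-g_0)|_{g_0}+|\nabla_{g_0}^j(\Psi^*J-J_0)|_{g_0}=O(\rho^{-\varepsilon-j})\quad\text{for all }j\ge0.$$

We use the following result, proved by means of symplectic homology.

**Theorem (Li–Zhou [LZ1, Theorem 1.3(1)]).** *If $\mathbb C^m$ carries a complete asymptotically conical Kähler metric with cone $\mathcal C$, then the vertex of $\mathcal C$ is Gorenstein and klt, with minimal log discrepancy $m$.*

By Theorem B, **the vertex of any such cone is smooth.**

### Proof of Theorem C

The deduction from smoothness is [LZ1, Theorem 1.3(2)]. We include a short argument, using the Lichnerowicz bound as in [GMSY].

Since its vertex is smooth, $\mathcal C\cong\mathbb C^m$. We may choose coordinates $z_j$ that are homogeneous of degrees $a_j>0$ for $\rho\,\partial_\rho$.

The cone metric is Ricci-flat. So its volume form is $e^{\psi}|dz_1\wedge\dots\wedge dz_m|^2$, with $\psi$ pluriharmonic on $\mathbb C^m\setminus0$. As $m\ge2$, $\psi$ extends across $0$. Homogeneity gives $\rho\,\partial_\rho\psi=2m-2\sum a_j$. Evaluating at $0$ yields $\sum a_j=m$.

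Each $z_j$ is harmonic, so it gives an eigenfunction on the link with eigenvalue $a_j(a_j+2m-2)$. The link has dimension $2m-1$ and Einstein constant $2m-2$. Lichnerowicz's bound gives $a_j\ge1$, so every $a_j=1$. By Obata's theorem, the link is the unit sphere.

The metric on $\mathbb C^m$ therefore has asymptotic volume ratio $1$. It is flat by the equality case of the Bishop–Gromov inequality. ∎

### Proof of Theorem D

The Borel–Moore homology of $\mathbb C^m$ vanishes below degree $2m$. Rational Poincaré duality on $\mathcal X$ then shows that $H^1(\mathcal X,\mathbb Q)=0$ and that $[\mathcal D]$ spans $H^2(\mathcal X,\mathbb Q)$. So $\mathcal O(\mathcal D)$ has a Hermitian metric of positive curvature, and $\mathcal X$ is projective by the Kodaira–Baily theorem.

Let $s$ be the section defining $\mathcal D$, and let $N=\mathcal O(\mathcal D)|_{\mathcal D}$. Stabilizers act faithfully on $N$, since an element acting trivially on the normal line would fix points outside $\mathcal D$. Hence

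$$\mathcal C=\operatorname{Spec}\bigoplus_{j\ge0}H^0(\mathcal D,N^j)$$

is smooth away from its vertex.

We check that the usual Tian–Yau form $i\partial\bar\partial\|s\|^{-2}$ is an asymptotically conical Kähler metric on $\mathbb C^m$ with cone $\mathcal C$. It is positive because the curvature is positive. In a chart $(u_0,u')$ with $s=u_0$, its potential is $e^{\phi(u_0,u')}|u_0|^{-2}$ with $\phi$ smooth. The model cone potential on $N$ minus its zero section is $\rho^2=e^{\phi(0,u')}|u_0|^{-2}$.

The normal exponential map of an orbifold Hermitian metric has the form

$$(u_0,u')\mapsto\big(u_0+O(|u_0|^2),\ u'+O(|u_0|)\big).$$

In the cylindrical coordinates $(\log u_0,u')$, it differs from the identity by $O(\rho^{-1})$, together with all derivatives. The ratio of the two potentials is $1+O(\rho^{-1})$ in the same sense. This gives the required estimates with $\varepsilon=1$.

So $\mathcal C$ is smooth, and $(\mathcal D,N)=(\mathbb P(w_1,\dots,w_m),\mathcal O(1))$. We have $H^1(\mathcal X,\mathcal O)=0$, and $H^1(\mathcal D,N^j)=0$ for $j\ge0$. By induction, $H^1(\mathcal X,\mathcal O(j\mathcal D))=0$ for all $j\ge0$.

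Therefore the section ring $S$ of $\mathcal O(\mathcal D)$ satisfies $S/sS=\mathbb C[z_1,\dots,z_m]$. It follows that $S=\mathbb C[s,z_1,\dots,z_m]$, with weights $1,w_1,\dots,w_m$. Since stabilizers act faithfully on $\mathcal O(\mathcal D)$, we conclude that

$$\mathcal X=[(\operatorname{Spec}S\setminus0)/\mathbb G_m]=\mathbb P(1,w_1,\dots,w_m),\qquad\mathcal D=\{s=0\}.\qquad∎$$
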